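\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\calG}{\mathcal{G}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\done}{\hspace*{20pt}$\Box$\bigskip}

\begin{document}

\title{End-to-end Distance at Arbitrary Coupling for a Hierarchical Self-Avoiding Walk in Four Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brydges and Imbrie proved that a self-repelling walk on the four-dimensional hierarchical lattice has end-to-end distance of order $\sqrt T(\ln T)^{1/8}$, provided the repulsion is sufficiently weak.

We prove this law for every positive strength of repulsion, and for the strictly self-avoiding walk. We also obtain the asymptotics of the partition function and of the law of the endpoint, with relative error $O(1/\ln T)$ and with an explicit correction of order $\ln\ln T/\ln T$. The proof uses a renormalization group which acts on pieces of the walk. An insertion argument, which needs no small parameter, shows that the critical trajectory always converges to the free fixed point.
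\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

In four dimensions, a self-repelling walk of duration $T$ is predicted to travel a distance of order $T^{1/2}(\ln T)^{1/8}$, however strong the repulsion may be \cite{BLZ,MS}. On a hierarchical lattice this was proved by Brydges and Imbrie \cite{BI1,BI2}, building on \cite{BEI}. Their method is perturbative and requires a small coupling constant $\lambda$. The purpose of this paper is to remove that requirement.

Fix an integer $L\ge2$ and put
\[
n=L^4,\qquad p=L^{-2},\qquad q=1-p .
\]
Thus $n=p^{-2}$ and $p\le\frac14$. The hierarchical lattice is the group $\calG=\bigoplus_{i\ge0}\mathbb Z_n$. Let $B_k$ be the subgroup of the $n^k$ elements whose coordinates of index $\ge k$ vanish. Its cosets are called {\em $k$-blocks}. We set $|0|=0$, and $|x|=L^k$ on the shell $S_k=B_k\setminus B_{k-1}$.

The non-interacting walk $\omega$ starts at $0$ and consists of {\em visits} separated by independent {\em steps}. A step chooses a {\em level} $l\ge1$ with probability $qp^{l-1}$, and then adds a uniform element of $B_l$ to the position. Every step starts a new visit, even if the position is unchanged. The level exceeds $k$ with probability $p^k$, and a displacement $x\ne0$ has probability proportional to $|x|^{-6}$. We treat two models together.
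\begin{itemize}
\item[(C)] Time is continuous, and visits have independent exponential durations of mean one. We take $v(\tau)=\tau^2$ and $0<\lambda<\infty$.
\item[(D)] Time runs through $1,2,\dots$, and each visit has duration one. We take $v(\tau)=\tau(\tau-1)$ and $0<\lambda\le\infty$, with $\infty\cdot0=0$.
\end{itemize}
Let $\tau(x)$ be the time spent at $x$ up to time $T$, and define
\[
c_T=E\Big(e^{-\lambda\sum_xv(\tau(x))}\Big),\qquad
P^T_\lambda(y)=\frac1{c_T}E\Big(e^{-\lambda\sum_xv(\tau(x))}\,1_{\{\omega(T)=y\}}\Big).
\]
The corresponding expectation is $E^T_\lambda$. Model (C) is the model of \cite{BEI,BI1}. Model (D) with $\lambda=\infty$ is the strictly self-avoiding walk on $T$ sites with step weights $|x-y|^{-6}$. In both cases $P_0(t,x)$ and $E_0$ denote the transition probability and the expectation of the non-interacting walk in {\em continuous} time.

Our main result is the following.

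\begin{theorem}\label{main}
Let $L\ge2$. Consider (C) with any $0<\lambda<\infty$, or (D) with any $0<\lambda\le\infty$. Put
\begin{equation}\label{ell}
\ell(T)=\ln T+\kappa\ln\ln T,\qquad
\kappa=\frac14-\frac{11}{8}\,\frac{L^4+4L^2+1}{L^4-1}\,\ln L .
\end{equation}
There are constants $\beta^c\in\mathbb R$ and $A>0$ such that, with $T^*=A\,T\,\ell(T)^{1/4}$, the following hold as $T\to\infty$ for each $0<\alpha<2$.
\begin{itemize}
\item[(1)] $\displaystyle E^T_\lambda(|\omega(T)|^\alpha)^{1/\alpha}=\Big(1+O\Big(\frac1{\ln T}\Big)\Big)E_0(|\omega(T^*)|^\alpha)^{1/\alpha}$.
\item[(2)] $\displaystyle\sum_x\Big(1+\frac{|x|}{\sqrt{T^*}}\Big)^\alpha\,\big|P^T_\lambda(x)-P_0(T^*,x)\big|=O\Big(\frac1{\ln T}\Big)$.
\item[(3)] $\displaystyle c_T=A\,e^{\beta^cT}\ell(T)^{1/4}\Big(1+O\Big(\frac1{\ln T}\Big)\Big)$.
\end{itemize}
\end{theorem}

Since $E_0(|\omega(t)|^\alpha)^{1/\alpha}\asymp\sqrt t$, part (1) shows that the end-to-end distance is of order $\sqrt T(\ln T)^{1/8}$. It extends Theorem 1.2 of \cite{BI1} from small $\lambda$ to all positive $\lambda$, with an error of the same order in $T$.

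\bigskip
{\bf Conventions.} Constants may depend on the model and on $L,\lambda,\alpha$. The value of $C$ may change from line to line. Densities, integrals and convolutions in the time variable refer to Lebesgue measure on $(0,\infty)$ in (C), and to counting measure on $\{1,2,\dots\}$ in (D). The unit mass at time $0$ is denoted by $\delta$.

\subsection{Strands and the end-to-end distance}

Introduce a killing rate $\beta\in\mathbb R$. A finite family of paths with total local time $\tau$ is given the weight
\[
W=\exp\Big(-\beta\sum_x\tau(x)-\lambda\sum_xv(\tau(x))\Big).
\]
For two families $\sigma,\sigma'$ we have
\begin{equation}\label{W}
W(\sigma\cup\sigma')=W(\sigma)W(\sigma')e^{-U(\sigma,\sigma')},\qquad
U(\sigma,\sigma')=2\lambda\sum_x\tau_\sigma(x)\tau_{\sigma'}(x)\ge0 .
\end{equation}
The quantity $I=1-e^{-U}$ is subadditive in each argument, and it vanishes unless $\sigma$ and $\sigma'$ share a site.

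A {\em $k$-strand} is a non-interacting walk started at a uniform point of $B_k$ and stopped just before its first step of level greater than $k$. We use the same name for its translates to other $k$-blocks. Let $\sigma,\sigma'$ be independent $k$-strands, with durations $|\sigma|,|\sigma'|$. Define densities $\mu_k,\nu_k$ by
\begin{align*}
\mu_k(t)\,dt&=E\big(W(\sigma);\ |\sigma|\in dt\big),\\
\nu_k(t)\,dt&=E\big(W(\sigma)W(\sigma')I(\sigma,\sigma');\ |\sigma|+|\sigma'|\in dt\big),
\end{align*}
and put
\[
a_k=\int\mu_k,\qquad h_k=\int t\,\mu_k(t)\,dt,\qquad D_k=\int\nu_k .
\]
Without interaction or killing, $a_k=1$, $h_k=L^{2k}$ and $D_k=0$. The number $D_k$ is our running coupling constant. The next proposition describes the critical trajectory.

\begin{proposition}\label{flow}
There are $\beta^c\in\mathbb R$ and $A_0>0$ such that, at $\beta=\beta^c$ and as $k\to\infty$,
\begin{itemize}
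\item[(1)] $1\le a_k\le1+O(1/k)$ and $D_k=O(1/k)$;
\item[(2)] $\Lambda_k\equiv L^{2k}/h_k=A_0\,(k-\vartheta\ln k)^{1/4}(1+O(1/k))$, where
\[
\vartheta=\frac{11}{16}\,\frac{1+4p+p^2}{1-p^2}.
\]
\end{itemize}
\end{proposition}

The proof is in Section 4. Its main step is to show that $D_k\to0$. We bound $D_k$ by a constant times $\rho_k^2$, where $\rho_k$ is the weight of two mutually repelling walks issuing from one point. On the other hand, an intersection of these two walks can be created at any scale $j<k$, with weight proportional to $D_j$. This forces $\rho_k\to0$ if $\sum D_j=\infty$. Thus $D_k\to0$ whether or not the sum converges.

To pass to fixed $T$ we show that the duration of a critical strand is nearly exponential. Let $e_h$ be the density with mean $h$ which is exponential in (C) and geometric in (D).

\begin{proposition}\label{duration}
Let $\beta=\beta^c$. There is a $c\in(0,p/100]$ such that, with $\|f\|_{(k)}=\|e^{ct/h_k}f(t)\|_{L^2(dt)}$, for all large $k$,
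\[
\|\mu_k-e_{h_k}\|_{(k)}\le\frac{C}{k\sqrt{h_k}},\qquad
\nu_k(t)\le\frac{C}{kh_k}\,e^{-ct/h_k}.
\]
\end{proposition}

Section 3 derives Proposition \ref{duration} and Theorem \ref{main} from Proposition \ref{flow}.

\subsection{Additional remarks}

The formula for the logarithmic factor in \cite[(1.8), (1.10)]{BI1} corresponds to $\kappa=\frac14$. The argument given there determines that factor only up to a multiple $e^{O(\lambda)}$; see Proposition 1.5(5) of that paper. Such a multiple is large enough to conceal the second term of $\kappa$ in (\ref{ell}), which comes from the third order of the coupling constant recursion.

In two respects \cite{BI1} contains information that we do not recover: it allows complex $\lambda$, and its bounds are uniform as $\lambda\to0$. We make no claim about the lattice $\mathbb Z^4$.

\bigskip
{\bf Related work.} On $\mathbb Z^d$ with $d\ge5$ the strictly self-avoiding walk is diffusive \cite{HS}. On $\mathbb Z^4$, logarithmic corrections at small coupling are known for the susceptibility \cite{BBS} and for correlation lengths of finite order \cite{BSTW}. We know of no earlier proof of logarithmic corrections for the four-dimensional self-avoiding walk at strong coupling, on either lattice.

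Strong coupling has been reached for other models at their critical dimension. Hara, Hattori and Watanabe \cite{HHW} proved triviality of the hierarchical Ising model with computer assistance. Aizenman and Duminil-Copin \cite{ADC} proved it on $\mathbb Z^4$, and Hutchcroft \cite{H} found logarithmic corrections for hierarchical percolation. We take from \cite{ADC,H} the idea that interaction on many scales improves a tree bound, and so forces the coupling to vanish. The insertion argument by which we implement this is specific to walks. Tree bounds for polymers go back to \cite{BFF}.

The recursion of Lemma \ref{poisson} is a probabilistic form of the zero-component hierarchical recursion, which is treated by supersymmetry in \cite{BEI}. Expansion in eigenfunctions near the free fixed point is classical \cite{BS,GK}. The comparison of unstable, neutral and stable modes in Section 4 is of the kind used in \cite{MZ}.

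\section{The Non-interacting Walk and the Strand Recursion}

Let $\upsilon_k$ be the uniform probability on $B_k$. If the highest level used up to time $t$ is $k+1$, then the non-interacting walk has law $\upsilon_{k+1}$ at time $t$. Hence
\begin{equation}\label{P0}
P_0(t,\cdot)=e^{-t}\upsilon_0+\sum_{k\ge0}\big(e^{-p^{k+1}t}-e^{-p^kt}\big)\upsilon_{k+1},
\end{equation}
in agreement with \cite[(2.9)]{BI1}. The coefficient of $\upsilon_{k+1}$, and the result of applying $t\partial_t$ to it, are bounded by $C\min\{p^kt,(p^kt)^{-1}\}$. The coefficient is bounded below when $p^kt\asymp1$. Therefore, for $t\ge1$ and $0<\alpha<2$,
\begin{equation}\label{free}
E_0(|\omega(t)|^\alpha)\asymp t^{\alpha/2},\qquad
\sum_x\big(1+|x|/\sqrt t\,\big)^\alpha\,|t\partial_tP_0(t,x)|\le C .
\end{equation}

We now turn on the interaction. Let $Z_k(t)$ be the expected weight of the walk up to time $t$, restricted to the event that all its steps have level at most $k$. Then $\mu_k=p^kZ_k$. Since $\sum_{x\in B_k}\tau(x)^2\ge t^2/n^k$, the function $\mu_k$ is bounded and decays faster than any exponential. In (C) it is continuous.

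A $(k+1)$-strand is a concatenation of $M$ independent $k$-strands, where $P(M=m)=pq^{m-1}$. Each of them lies in an independent uniform choice among the $n$ $k$-blocks of $B_{k+1}$. All our recursions come from this observation. Put
\[
\pi_k=p\delta+q\mu_k,\qquad \Phi(u)=\frac{pu}{1-qu},\qquad a^*=\frac1{pq(1-1/n)} .
\]

\begin{lemma}\label{ineq}
For all real $\beta$ and all $k\ge0$:
\begin{itemize}
\item[(1)] $\mu_{k+1}=\pi_{k+1}*\mu_k-\calE_k$, where $0\le\calE_k\le\pi_{k+1}^{*2}*\nu_k$;
\item[(2)] $\nu_{k+1}\le\pi_{k+1}^{*4}*\nu_k$;
\item[(3)] $\mu_{k+1}\le\sum_{m\ge1}pq^{m-1}\mu_k^{*m}$;
\item[(4)] $a_{k+1}\ge a_k^2/a^*$, \ $h_{k+1}\ge ph_k$, \ and $D_{k+1}\ge p^4D_k>0$.
\end{itemize}
\end{lemma}

{\em Proof.} Let $\gamma_m$ be the weighted law of the total duration of $m$ independent $k$-strands in uniformly chosen $k$-blocks of $B_{k+1}$, with $\gamma_0=\delta$. Then $\mu_{k+1}=\sum_{m\ge1}pq^{m-1}\gamma_m$, so
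\begin{equation}\label{pi}
\sum_{m\ge0}q^m\gamma_m=p^{-1}\pi_{k+1}.
\end{equation}
By (\ref{W}), $\gamma_m\le\mu_k^{*m}$, which gives (3).

For (1), apply (\ref{W}) to the last $k$-strand and the union of the others, and write $e^{-U}=1-I$. The term $1$ gives $\pi_{k+1}*\mu_k$, and the term $I$ defines $\calE_k$. By subadditivity, $I$ is at most a sum over the choice of an earlier strand which interacts with the last one. These two strands lie in the same block with probability $1/n$. Drop all other interactions, except those within the group of strands before the chosen one and those within the group between the two. By (\ref{pi}),
\[
\calE_k\le pq\,n^{-1}(p^{-1}\pi_{k+1})^{*2}*\nu_k=pq\,\pi_{k+1}^{*2}*\nu_k .
\]
For (2), choose one $k$-strand in each of the two $(k+1)$-strands. There are now four groups, and the bound is $p^2n^{-1}(p^{-1}\pi_{k+1})^{*4}*\nu_k=\pi_{k+1}^{*4}*\nu_k$.

For the first bound in (4), keep only the event that $M=2$ and the two blocks differ. For the others, keep only $M=1$ in each strand. Finally, $D_0>0$ because $\lambda>0$. \done

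Let $w_k(m)$ be the expected weight of the union of $m$ independent $k$-strands in $B_k$. Thus $w_k(0)=1$, $w_k(1)=a_k$ and $w_k(2)=a_k^2-D_k$. Given $m$ independent $(k+1)$-strands, let $N_b$ be the number of their $k$-strands in the block $b$. Different blocks do not interact, so
\[
w_{k+1}=\calR w_k,\qquad(\calR w)(m)\equiv E\prod_bw(N_b).
\]
This holds also for complex $\beta$.

The recursion simplifies when $m$ is Poisson distributed. For $y\ge0$ define
\[
F[w](y)=\sum_{m\ge0}e^{-py}\frac{(py)^m}{m!}\,w(m),\qquad F_k=F[w_k].
\]
Let $Y_y$ be the sum of a Poisson$(py/q)$ number of independent exponential variables of mean $q$, and put $\M G(y)=E\,G(Y_y)$. Then
\begin{equation}\label{M}
\M e^{sy}=\exp\Big(\frac{psy}{1-qs}\Big)\quad(s<1/q),\qquad
\M y=py,\qquad\M y^2=p^2y^2+2pqy .
\end{equation}

\begin{lemma}\label{poisson}
For every nonnegative $w$ we have $F[\calR w]=\M(F[w]^n)$. Moreover, for real $\beta$,
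\begin{equation}\label{Fbound}
e^{(a_k-1)py}\big(1-\tfrac12D_k(py)^2\big)\le F_k(y)\le e^{(a_k-1)py}.
\end{equation}
\end{lemma}

{\em Proof.} A Poisson$(py)$ number of $(k+1)$-strands contains $N$ $k$-strands, where
\[
E\,z^N=\exp\Big(-py\,\frac{1-z}{1-qz}\Big)=E\,e^{-(1-z)npY_y}
\]
by (\ref{M}) and $np=1/p$. So $N$ may be realized as a Poisson variable with random mean $npY_y$. Given $Y_y$, the $N_b$ are then independent Poisson$(pY_y)$ variables. This proves the recursion.

The inequalities $1-\sum_{i<j}I_{ij}\le\prod_{i<j}(1-I_{ij})\le1$ give
\[
a_k^m-\binom m2a_k^{m-2}D_k\le w_k(m)\le a_k^m ,
\]
and (\ref{Fbound}) follows by summation. \done

\section{The Self-Avoiding Walk at Fixed Time}

Throughout this section we assume Proposition \ref{flow} and take $\beta=\beta^c$. In particular $h_{k+1}=p^{-1}h_k(1+O(1/k))$. We shall often use the fact that a nonnegative sequence with $x_{k+1}\le\theta x_k+C/k$ and $\theta<1$ is $O(1/k)$.

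Write $\hat f(s)=\int e^{-st}f(t)\,dt$. In (D) we always take $|\mathrm{Im}\,s|\le\pi$. Lemma \ref{ineq}(1) gives
\begin{equation}\label{lap}
\hat\mu_{k+1}=\Phi(\hat\mu_k)-\frac{\hat\calE_k}{1-q\hat\mu_k}.
\end{equation}
We have $\hat e_h=(1+h\zeta)^{-1}$, with $\zeta=s$ in (C) and $\zeta=e^s-1$ in (D). Hence
\begin{equation}\label{eh}
\Phi(\hat e_h)=\hat e_{h/p},\qquad
|\hat e_h(s)|\le\frac C{1+h|s|}\quad\text{if }h\ge2,\ |\mathrm{Re}\,s|\le\frac1{2h}.
\end{equation}

We first show that no periodicity survives from small scales.

\begin{lemma}\label{aper}
For each $\theta_0>0$, $\sup_{|\theta|\ge\theta_0}|\hat\mu_k(i\theta)|\to0$ as $k\to\infty$.
\end{lemma}

{\em Proof.} In (C), $\mu_1$ is an integrable function, and in (D) it charges both $1$ and $2$. So there is an $\eta>0$ with $|\hat\mu_1(i\theta)|\le a_1-\eta$ for all $|\theta|\ge\theta_0$. Put $\tilde w_1(m)=w_1(m)-\eta1_{\{m=1\}}$ and $\tilde w_{k+1}=\calR\tilde w_k$. By induction,
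\[
|w_k(m;\beta^c+i\theta)|\le\tilde w_k(m)\le w_k(m).
\]
In particular $|\hat\mu_k(i\theta)|\le\tilde w_k(1)$. Keeping only the term $M=1$ shows that $a_k-\tilde w_k(1)\ge p^{k-1}\eta$. So for each $k$ the nonnegative function $G_k=F_k-F[\tilde w_k]$ satisfies $G_k(y)\ge\gamma y$ on $[0,40]$, for some $\gamma>0$ depending on $k$.

By (\ref{Fbound}), $F_k\to1$ uniformly on $[0,40]$. Hence there is a $\gamma_0>0$ with the following property. If $k$ is large, $\gamma\le\gamma_0$, and $G_k\ge\gamma y$ on $[0,40]$, then $F_k^n-F[\tilde w_k]^n\ge0.9\,n\gamma y$ on $[0,40]$. This difference is nonnegative everywhere, so it is at least $0.9\,n\gamma(y-y^2/40)$ for all $y\ge0$. By Lemma \ref{poisson} and (\ref{M}),
\[
G_{k+1}(y)\ge0.9\,n\gamma py\Big(1-\frac{py+2q}{40}\Big)\ge2\gamma y\qquad(0\le y\le40).
\]
Thus $G_k\ge\gamma_0y$ on $[0,40]$ for all large $k$. Differentiation at $y=0$ gives $\tilde w_k(1)\le a_k-\gamma_0/p$.

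It follows that $u\equiv\limsup_k\sup_{|\theta|\ge\theta_0}|\hat\mu_k(i\theta)|<1$. Since $|\hat\calE_k(i\theta)|\le CD_k\to0$, (\ref{lap}) gives $u\le\Phi(u)$. But $\Phi(u)<u$ on $(0,1)$, so $u=0$. \done

{\em Proof of Proposition \ref{duration}.} All statements below are for large $k$.

\medskip
{\em Step 1: exponential moments.} For $\gamma\ge0$ put $X_k(\gamma)=\int(e^{\gamma t}-1-\gamma t)\mu_k(t)\,dt$. The integrand is nonnegative. So if $X_k\le\gamma h_k\le p/100$, then Lemma \ref{ineq}(3) and Taylor's formula give
\begin{align*}
X_{k+1}&\le\Phi(a_k+\gamma h_k+X_k)-\Phi(a_k)-\Phi'(a_k)\gamma h_k\\
&\le\Phi'(a_k)X_k+C_0(\gamma h_k)^2 ,
\end{align*}
with $C_0$ depending only on $p$. Choose $k_0$ so that for $k\ge k_0$ this holds, and also $h_{k+1}\ge3h_k\ge6$ and $\Phi'(a_k)(h_k/h_{k+1})^2\le\frac12$. The last condition is possible because its left side tends to $p$. Choose $C_1\ge2C_0$ so that $X_{k_0}\le C_1(\gamma h_{k_0})^2$ for $\gamma h_{k_0}\le1$. Put $c=\min\{1/C_1,p/100\}$. By induction,
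\[
X_k(\gamma)\le C_1(\gamma h_k)^2\le\gamma h_k\qquad\text{for }k\ge k_0,\ \gamma h_k\le c .
\]
Thus for large $k$, on the strip $\calS_k=\{|\mathrm{Re}\,s|\le c/h_k\}$,
\begin{equation}\label{mass}
|\hat\mu_k|,\ |\hat e_{h_k}|\le1+3c .
\end{equation}

By Lemma \ref{ineq}(2) and the inequality $e^{x/3}\le1+\frac13e^x$,
\[
\hat\nu_{k+1}(-c/h_{k+1})\le(1+3c)^4\big(D_k+\tfrac13\hat\nu_k(-c/h_k)\big).
\]
Hence $\hat\nu_k(-c/h_k)\le C/k$, and $|\hat\calE_k|\le C/k$ on $\calS_{k+1}$.

\medskip
{\em Step 2: low frequencies.} Put $\Delta_k=\hat\mu_k-\hat e_{h_k}$. By (\ref{lap}), (\ref{eh}) and (\ref{mass}), on $\calS_{k+1}$ we have
\begin{equation}\label{Delta}
\Delta_{k+1}=m_k\Delta_k+r_k,\qquad m_k=\frac p{(1-q\hat\mu_k)(1-q\hat e_{h_k})},
\end{equation}
where
\[
|m_k|\le\frac{1.1}p,\qquad|r_k|\le\frac C{k(1+h_k|s|)}+C|\hat\calE_k|\le\frac Ck .
\]
The first term in the bound on $r_k$ accounts for $\hat e_{h_k/p}-\hat e_{h_{k+1}}$.

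Let $\bar\Delta_k$ be the supremum of $|\Delta_k|$ on the disc $|s|h_k\le c$. We have $\Delta_k(0)=O(1/k)$ and $\Delta_k'(0)=0$. The Schwarz lemma therefore gives
\[
\bar\Delta_{k+1}\le\frac{1.1}p\Big(\frac{h_k}{h_{k+1}}\Big)^2\bar\Delta_k+\frac Ck\le\frac12\bar\Delta_k+\frac Ck .
\]
So $\bar\Delta_k\le C/k$. Applying (\ref{Delta}) a bounded number of times, we obtain for each fixed $R$
\begin{equation}\label{low}
|\Delta_k(s)|\le C_R/k\qquad(s\in\calS_k,\ |s|h_k\le R).
\end{equation}

\medskip
{\em Step 3: high frequencies.} By (\ref{eh}), fix $R$ so that $|\hat e_{h_k}(s)|\le\frac1{20}$ whenever $s\in\calS_k$ and $|s|h_k\ge R$. We claim that
\begin{equation}\label{high}
|\hat\mu_k(s)|\le\tfrac1{10}\qquad(s\in\calS_k,\ |s|h_k\ge R).
\end{equation}
Take $k_1$ large. By (\ref{lap}), the bound $|\hat\mu_j(s)|\le\frac1{10}$ passes from $j$ to $j+1$ when $k_1\le j<k$. It suffices to prove this bound for one $j\in[k_1,k]$.

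Suppose first that $|s|h_{k_1}<R$. Take the first $j>k_1$ with $|s|h_j\ge R$. Then $|s|h_j\le2R/p$, and (\ref{low}) gives the bound if $k_1$ was chosen large enough.

Suppose instead that $|s|h_{k_1}\ge R$. For large $k$ this implies $|\mathrm{Im}\,s|\ge\theta_0\equiv R/(2h_{k_1})$. Lemma \ref{aper} provides a fixed $j\ge k_1$ with $|\hat\mu_j(i\theta)|\le\frac1{20}$ for $|\theta|\ge\theta_0$. Also $|\hat\mu_j(s)-\hat\mu_j(i\,\mathrm{Im}\,s)|\le C_j|\mathrm{Re}\,s|$, which tends to $0$ uniformly on $\calS_k$ as $k\to\infty$. This proves (\ref{high}).

\medskip
{\em Step 4: $L^2$ bounds.} We use Plancherel's theorem on the line $\mathrm{Re}\,s=-c/h_{k+1}$, and the inequality $\|f\|_{(k+1)}\le\|f\|_{(k)}$. Split the line according to whether $|s|h_k\ge R$. Lemma \ref{ineq}(3), (\ref{mass}) and (\ref{high}) give
\[
\|\mu_{k+1}\|_{(k+1)}\le\frac p{0.9}\|\mu_k\|_{(k)}+Ch_k^{-1/2}.
\]
Since $(h_{k+1}/h_k)^{1/2}p\to p^{1/2}\le\frac12$, we get $\|\mu_k\|_{(k)}\le Ch_k^{-1/2}$.

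By Young's inequality, $\pi_{k+1}^{*4}=p^4\delta+f_k$ with $\|f_k\|_{(k+1)}\le Ch_k^{-1/2}$. Lemma \ref{ineq}(2) and Step 1 now give
\[
\|\nu_{k+1}\|_{(k+1)}\le p^4\|\nu_k\|_{(k)}+Ch_k^{-1/2}/k ,
\]
so $\|\nu_k\|_{(k)}\le Ch_k^{-1/2}/k$. Using the Cauchy--Schwarz inequality instead,
\[
\sup_te^{ct/h_{k+1}}\nu_{k+1}(t)\le p^4\sup_te^{ct/h_k}\nu_k(t)+\frac C{kh_k}.
\]
This proves the stated bound on $\nu_k$. By Lemma \ref{ineq}(1) we also have
\begin{equation}\label{Ebound}
\|\calE_k\|_{(k+1)}\le\frac C{k\sqrt{h_k}},\qquad\calE_k(t)\le\frac C{kh_k}e^{-ct/h_{k+1}} .
\end{equation}
In (C) the second bound holds at every $t$, because $\calE_k$ is continuous.

Finally, $|m_k|\le p/0.81$ where $|s|h_k\ge R$, and (\ref{low}) applies elsewhere. So (\ref{Delta}) gives
\[
\|\mu_{k+1}-e_{h_{k+1}}\|_{(k+1)}\le\frac p{0.81}\|\mu_k-e_{h_k}\|_{(k)}+\frac C{k\sqrt{h_k}} .
\]
Since $p^{1/2}/0.81<1$, the proposition follows. \done

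{\em Proof of Theorem \ref{main}.} Enlarge $k_0$ so that the bounds above hold for all $k\ge k_0$. Put $Z(T,x)=e^{-\beta^cT}c_TP^T_\lambda(x)$. Let $K$ be the first $k\ge k_0$ with $h_k\ge4T$, and write $\Lambda=\Lambda_K$. Then $h_K\asymp T$ and $L^{2K}\asymp\Lambda T\asymp TK^{1/4}$. Hence
\[
2K\ln L=\ln T+\tfrac14\ln\ln T+O(1).
\]
Since $\kappa=\frac14-2\vartheta\ln L$, Proposition \ref{flow}(2) gives
\begin{equation}\label{Lam}
\Lambda=A\,\ell(T)^{1/4}(1+O(1/K)),\qquad A=A_0(2\ln L)^{-1/4}.
\end{equation}
We shall prove that
\begin{equation}\label{goal}
\sum_x(1+|x|/L^K)^\alpha\,\big|Z(T,x)-\Lambda P_0(\Lambda T,x)\big|\le C\Lambda/K .
\end{equation}
Summing over $x$ then gives $e^{-\beta^cT}c_T=\Lambda(1+O(1/K))$, which is (3). Dividing by this quantity, and using (\ref{free}) and (\ref{Lam}) to replace $\Lambda T$ by $T^*$, gives (2). Part (1) follows from (2) and (\ref{free}).

Let $Y_k(x)$ be the contribution to $Z(T,x)$ of the walks whose highest level is $k+1$. Cut such a walk at its last step of level $k+1$, and drop the interaction between the two parts. The endpoint becomes uniform, so
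\[
Y_k(x)\le H_k(T)\,\upsilon_{k+1}(x),\qquad H_k\equiv qp^kZ_{k+1}*Z_k .
\]
Also $\sum_xY_k(x)=Z_{k+1}(T)-Z_k(T)$. With $E_k=p^{-k-1}\calE_k$, Lemma \ref{ineq}(1) reads
\begin{equation}\label{Zrec}
Z_{k+1}=Z_k+H_k-E_k .
\end{equation}
Therefore
\begin{equation}\label{Y}
\sum_x|Y_k(x)-H_k(T)\upsilon_{k+1}(x)|=E_k(T).
\end{equation}

Let $k_*=\lceil K/2\rceil$. For $k\ge k_*$ define the comparison functions
\[
\bar h_k=p^{-k}/\Lambda,\qquad\bar Z_k=p^{-k}e_{\bar h_k},\qquad\bar H_k=qp^k\bar Z_{k+1}*\bar Z_k .
\]
By (\ref{eh}), $\bar Z_{k+1}=\bar Z_k+\bar H_k$. Also $\bar Z_k\le\Lambda$ and $\bar h_K=h_K$. We consider three ranges of $k$.

\medskip
{\em The range $k<k_*$.} For $k_0\le k<k_*$, Proposition \ref{duration} and the Cauchy--Schwarz inequality give $H_k(T)\le C\Lambda e^{-cT/h_{k_*}}$. Moreover $Z_{k_0}(T)\le Ce^{-T}$, and $T/h_{k_*}\ge T^{1/3}$ for large $T$. By (\ref{Zrec}), $Z_{k_*}(T)=O(1/T)$. The corresponding walks end in $B_{k_*}$.

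\medskip
{\em The range $k_*\le k<K$.} For $k_*\le k\le K$, the ratio $h_k/\bar h_k=\Lambda/\Lambda_k$ lies in $[\frac12,2]$ and equals $1+O((K-k+1)/K)$. For $h\ge2$ we have $|\partial_he_h(t)|\le Ch^{-2}(1+t/h)e^{-t/h}$. Hence
\[
\|\mu_k-e_{\bar h_k}\|_{(k)}\le Ch_k^{-1/2}(K-k+1)/K .
\]
The Cauchy--Schwarz inequality and (\ref{Ebound}) give, for some $c'>0$,
\begin{equation}\label{mid}
|H_k(T)-\bar H_k(T)|+E_k(T)\le C\frac\Lambda K(K-k)\exp(-c'p^{k-K}).
\end{equation}

\medskip
{\em The range $k\ge K$.} Here all norms are taken on $(0,T]$. Put $z_k=\|Z_k\|_1$. By Proposition \ref{duration}, $p^Kz_K\le T/h_K+O(1/K)\le\frac13$. By (\ref{Zrec}), $z_{k+1}^{-1}\ge z_k^{-1}-qp^k$. It follows that $z_k\le\frac12p^{-K}$ for all $k\ge K$, and so
\[
\|\pi_{k+1}\|_1\le p(1+p^{k-K}),
\]
where the mass at $0$ is included. Iterating Lemma \ref{ineq}(2) gives $\|\nu_k\|_\infty\le Cp^{4(k-K)}/(Kh_K)$. Lemma \ref{ineq}(1) then gives
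\[
\|E_k\|_\infty\le C\Lambda p^{3(k-K)}/K .
\]

Let $d_k=\|Z_k-\bar Z_k\|_2$. Proposition \ref{duration} gives $d_K\le C\Lambda\sqrt T/K$. We have
\[
H_k-\bar H_k=qp^k\big[Z_{k+1}*(Z_k-\bar Z_k)+(Z_{k+1}-\bar Z_{k+1})*\bar Z_k\big],
\]
and $\|\bar Z_k\|_1\le\Lambda T\le\frac14p^{-K}$. So (\ref{Zrec}) and Young's inequality give
\[
(1-\tfrac14p^{k-K})\,d_{k+1}\le(1+\tfrac12p^{k-K})\,d_k+\sqrt T\,\|E_k\|_\infty .
\]
Thus $d_k\le C\Lambda\sqrt T/K$ and $\|Z_k\|_2\le C\Lambda\sqrt T$ for all $k\ge K$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{top}
|H_k(T)-\bar H_k(T)|+E_k(T)\le C\frac\Lambda Kp^{k-K}.
\end{equation}

\medskip
On $B_{k+1}$ the weight in (\ref{goal}) is at most $C(1+L^{\alpha(k-K)})$. Since $\alpha<2$, we can sum (\ref{Y}), (\ref{mid}) and (\ref{top}) against this weight. This proves (\ref{goal}) with $\sum_{k\ge k_*}\bar H_k(T)\upsilon_{k+1}$ in place of $\Lambda P_0(\Lambda T,\cdot)$.

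In (C), $\bar Z_k(T)=\Lambda e^{-p^k\Lambda T}$. So this sum is $\Lambda$ times the part $k\ge k_*$ of (\ref{P0}) at $t=\Lambda T$. The remaining part of (\ref{P0}) has mass $e^{-p^{k_*}\Lambda T}=O(1/T)$ and is supported in $B_{k_*}$. In (D),
\[
\bar Z_k(T)=\Lambda(1-\Lambda p^k)^{T-1}=\Lambda e^{-p^k\Lambda T}+O(\Lambda^2p^k),
\]
and the additional errors have weighted sum $O(\Lambda^2p^{k_*})=o(\Lambda/K)$. This proves (\ref{goal}). \done

\section{The Critical Trajectory and its Limit}

This section proves Proposition \ref{flow}. We construct $\beta^c$, show that the trajectory tends to the free fixed point, and then compute the rate of approach.

\begin{lemma}\label{crit}
There is a $\beta^c\in\mathbb R$ at which $1\le a_k\le a^*$ for all $k$.
\end{lemma}

{\em Proof.} Consider the set of $\beta$ for which some $a_k<1$, and the set for which some $a_k>a^*$. Both are open, since each $a_k$ is continuous in $\beta$. Both are nonempty, since $a_0\to0$ as $\beta\to\infty$ and $a_0\to\infty$ as $\beta\to-\infty$. By Lemma \ref{ineq}(3), $a_k<1$ implies $a_{k+1}\le\Phi(a_k)<1$. By Lemma \ref{ineq}(4), $a_k>a^*$ implies $a_{k+1}>a^*$. The two sets are therefore disjoint, and they cannot cover $\mathbb R$. \done

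From now on $\beta=\beta^c$. A {\em $k$-tail} $\xi$ is a $k$-strand started at $0$, with its first visit deleted. It is empty with probability $p^k$. Otherwise it is a step followed by a $k$-strand. So
\begin{equation}\label{tail}
E\,W(\xi)=p^k+(1-p^k)a_k\le a^* .
\end{equation}
Let $\Sigma_l$ be the sum over $r\ge0$ of the expected weight of the visits following the first $r$ steps of the walk, on the event that these $r$ steps have level at most $l$. Then $p^l\Sigma_l$ is the expected weight of an $l$-tail, so $\Sigma_l\le a^*p^{-l}$.

\begin{lemma}\label{IR}
Let $0\le j<i\le k$. Let $V$ be the number of steps of a $k$-tail $\xi$ which have level greater than $j$ and land in $B_i$. Then $E(W(\xi)V)\le Cp^{j-i}$.
\end{lemma}

{\em Proof.} Mark one of the steps counted by $V$. What follows it is a $k$-strand, which we remove by (\ref{W}) at the cost of a factor $a^*$. Let $l$ be the highest level among the steps up to and including the marked one. The terms with $l\le i$ contribute at most $\Sigma_ip^j\le Cp^{j-i}$.

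If $l>i$, cut at the last of these steps which has level $l$, and drop the interaction across the cut. The part before the cut gives a factor $\Sigma_l$, and the step itself gives at most $p^{l-1}$. If this step is not the marked one, the remainder gives at most $a_0\Sigma_{l-1}p^j\le Cp^{j-l}$. In either case the landing point of the marked step is uniform in $B_l$ and independent of the weights. It lies in $B_i$ with probability $n^{i-l}$. So the contribution of $l$ is at most $Cp^{j-l}n^{i-l}=Cp^{j-i}p^{l-i}$, which we sum over $l>i$. \done

The next proposition is what replaces the assumption of weak coupling.

\begin{proposition}\label{triv}
As $k\to\infty$, $D_k\to0$ and $a_k\to1$.
\end{proposition}

{\em Proof.} Let $\xi,\xi'$ be independent $k$-tails, and put $\rho_k=E\,W(\xi\cup\xi')$.

\medskip
{\em Step 1: a tree bound.} Let $N_x$ be the number of visits of a $k$-strand $\sigma$ to $x$, and put $N=\sum_xN_x$. Since $I(\sigma,\sigma')\le\sum_xN_xN'_x$, translation invariance gives
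\[
D_k\le n^{-k}\big(E(W(\sigma)N)\big)^2 .
\]
To compute $E(W(\sigma)N)$, mark a visit, translate it to $0$, and reverse the part of $\sigma$ which precedes it. The steps are independent and symmetric. If there are $r$ visits before the mark and $r'$ after it, the probability of this length is
\[
p^k(1-p^k)^{r+r'}=p^{-k}\cdot p^k(1-p^k)^r\cdot p^k(1-p^k)^{r'} .
\]
So $E(W(\sigma)N)$ is $p^{-k}$ times the expected weight of one visit at $0$ together with two independent $k$-tails. By (\ref{W}) it is at most $p^{-k}a_0\rho_k$. Since $n=p^{-2}$,
\begin{equation}\label{tree}
D_k\le a_0^2\rho_k^2 .
\end{equation}

\medskip
{\em Step 2: an empty block.} Fix $J\ge1$, and let $i=j+J\le k$ with $j\ge0$. The shell $S_i$ contains at least $\frac12n^J$ $j$-blocks. A tail can enter one of them only by a step of level greater than $j$. Let $\Omega_j$ be the event that some $j$-block of $S_i$ is visited by neither $\xi$ nor $\xi'$. Off this event $V+V'\ge\frac12n^J$. By (\ref{W}), (\ref{tail}) and Lemma \ref{IR},
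\begin{equation}\label{empty}
E(W(\xi\cup\xi');\,\Omega_j)\ge\rho_k-Cn^{-J}p^{-J}=\rho_k-Cp^J ,
\end{equation}
with $C$ independent of $j,J,k$.

\medskip
{\em Step 3: insertion.} Let $U_i$ be the part of $U(\xi,\xi')$ which comes from sites in $S_i$, and let $U_i^c$ be the part from all other sites. Put $\chi_i=(1-e^{-U_i})e^{-U_i^c}$. Then $\sum_i\chi_i\le1$, because the sum is at most the probability that exactly one of a family of independent events occurs. Hence
\begin{equation}\label{chi}
\sum_iE\big(W(\xi)W(\xi')\chi_i\big)\le(a^*)^2 .
\end{equation}

On $\Omega_j$, choose an unvisited $j$-block $b\subset S_i$ by a fixed rule. Let $\sigma,\sigma'$ be independent $j$-strands in $b$. Call the first step of $\xi$ of level greater than $i$ its {\em exit step}; this may be the step which terminates $\xi$. Immediately before the exit step, insert a step of level $i$ to the starting point of $\sigma$, followed by $\sigma$. Leave the level and the landing point of the exit step unchanged, as well as everything after it. Call the resulting tail $\xi^+$. Form $\xi'^+$ from $\xi'$ and $\sigma'$ in the same way.

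The map $(\xi,\xi',\sigma,\sigma')\mapsto(\xi^+,\xi'^+)$ is injective. Indeed, in each new tail the inserted step is the last step of level greater than $j$ before the exit step.

Next we compare probabilities. The exit step has the same probability from every point of $B_i$. The inserted step, with its landing point, has probability $qp^{i-1}n^{-i}$. It takes the place of the factors $n^{-j}$ and $p^j$ which occur in the law of $\sigma$ for its starting point and its termination. So the probability element of $\xi^+$ is that of $(\xi,\sigma)$ multiplied by
\[
\eta_J=qp^{J-1}n^{-J}.
\]

Since $b$ was unvisited, $W(\xi^+)=W(\xi)W(\sigma)$ and $W(\xi'^+)=W(\xi')W(\sigma')$. The insertion adds $U(\sigma,\sigma')$ to $U_i$ and does not change $U_i^c$. Hence
\[
\chi_i(\xi^+,\xi'^+)\ge e^{-U(\xi,\xi')}I(\sigma,\sigma').
\]
Restricting the expectation to the image of the insertion map, we find
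\[
E\big(W(\xi)W(\xi')\chi_i\big)\ge\eta_J^2\,D_j\,E(W(\xi\cup\xi');\,\Omega_j).
\]
With (\ref{empty}) and (\ref{chi}) this yields
\begin{equation}\label{key}
\eta_J^2\,(\rho_k-Cp^J)\sum_{j=0}^{k-J}D_j\le(a^*)^2 .
\end{equation}

\medskip
{\em Step 4: conclusion.} If $\sum D_j<\infty$, then $D_k\to0$. Otherwise (\ref{key}) gives $\limsup\rho_k\le Cp^J$ for every $J$, and $D_k\to0$ by (\ref{tree}).

Integrating Lemma \ref{ineq}(1) gives $a_{k+1}\ge(p+qa_{k+1})a_k-CD_k$. Since $a_k,a_{k+1}\ge1$, this implies
\begin{equation}\label{a}
a_k-1\le p(a_{k+1}-1)+CD_k .
\end{equation}
So the finite number $\limsup(a_k-1)$ is at most $p$ times itself, and $a_k\to1$. \done

We now linearize at the fixed point $F=1$. Let $\calH=L^2((0,\infty),y^{-1}e^{-y}dy)$, with norm $\|\cdot\|$. Its elements are extended by $0$ at $y=0$. For $G\in\calH$,
\begin{equation}\label{kernel}
\M G(y)=e^{-py/q}\sum_{j\ge1}\frac{(py/q)^j}{j!}\int_0^\infty G(x)\frac{x^{j-1}e^{-x/q}}{q^j(j-1)!}\,dx .
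\end{equation}
This kernel is sub-Markov and symmetric with respect to $y^{-1}e^{-y}dy$, so $\M$ is a self-adjoint contraction on $\calH$. The Cauchy--Schwarz inequality in (\ref{kernel}) gives
\begin{equation}\label{der}
|(\M G)'(0)|+|(\M G)''(0)|\le C\|G\| .
\end{equation}

Define monic polynomials $Q_m$ by
\[
\exp\Big(\frac{uy}{1+u}\Big)=\sum_{m\ge0}Q_m(y)\frac{u^m}{m!}.
\]
For $m\ge1$, $Q_m$ is a multiple of $yL^{(1)}_{m-1}(y)$, where $L^{(1)}_{m-1}$ is a Laguerre polynomial. These $Q_m$ form an orthogonal basis of $\calH$, with $\|Q_m\|^2=m!\,(m-1)!$. By (\ref{M}), $\M$ replaces $u$ by $pu$ in the generating function. Thus
\[
n\M Q_m=p^{m-2}Q_m .
\]
The mode $Q_1=y$ is unstable, $Q_2=y^2-2y$ is neutral, and the others are stable. We write $[G]_m$ for the coefficient of $Q_m$ in $G$. Direct multiplication gives
\begin{equation}\label{prod}
Q_1Q_2=Q_3+4Q_2+2Q_1,\qquad Q_2^2=Q_4+8Q_3+16Q_2+8Q_1 .
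\end{equation}

Put
\[
\phi_k=1-F_k,\qquad g_k=[\phi_k]_2,\qquad\psi_k=\phi_k-g_kQ_2,\qquad\epsilon_k=a_k-1+D_k .
\]
We know that $0<\epsilon_k\to0$. By (\ref{Fbound}),
\begin{equation}\label{point}
|\phi_k(y)|\le\epsilon_k(y+y^2)e^{\epsilon_ky}.
\end{equation}
So for fixed $r$ and $m\ge1$, and large $k$, we have $\|(1+y)^r\phi_k^m\|\le C\epsilon_k^m$. Lemma \ref{poisson} becomes
\begin{equation}\label{rec}
\phi_{k+1}=n\M\Big(\phi_k-\frac{n-1}2\phi_k^2+\frac{(n-1)(n-2)}6\phi_k^3\Big)+O(\epsilon_k^4),
\end{equation}
with the error measured in $\calH$.

We shall use the following elementary fact. Suppose that $x_{k+1}=\theta x_k+O(t_k)$, where $t_k>0$ and $t_{k+1}/t_k\to1$. Suppose also that $\theta$ is an operator of norm less than $1$, or that $\theta$ is a number greater than $1$ and $x_k$ is bounded. Then $x_k=O(t_k)$. This follows by iterating forward in the first case and backward in the second.

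Since the trajectory did not start near the fixed point, we must exclude the possibility that it arrives along a stable direction.

\begin{lemma}\label{neutral}
For large $k$, $\epsilon_k\asymp|g_k|$ and $\|\psi_k\|\le Cg_k^2$.
\end{lemma}

{\em Proof.} By (\ref{a}) and Lemma \ref{ineq}(4), $\epsilon_{k+1}\ge c_1\epsilon_k$ for some $c_1>0$. Next,
\[
F_k'(0)=p(a_k-1),\qquad F_k''(0)=p^2\big((a_k-1)^2-D_k\big).
\]
Applying (\ref{der}) to $\phi_{k+1}=\M(1-F_k^n)$ gives $\epsilon_{k+1}\le C\|\phi_k\|+C\epsilon_k^2$. Together with (\ref{point}), these bounds show that $\|\phi_k\|\asymp\epsilon_k$.

Choose $m\ge2$ with $p^{m-1}\le c_1/2$. Let $\Pi$ be the projection onto the modes $Q_{m+1},Q_{m+2},\dots$. By (\ref{rec}),
\[
\frac{\|\Pi\phi_{k+1}\|}{\epsilon_{k+1}}\le\frac12\,\frac{\|\Pi\phi_k\|}{\epsilon_k}+C\epsilon_k ,
\]
so $\|\Pi\phi_k\|=o(\epsilon_k)$. The sequence $\phi_k/\epsilon_k$ is therefore precompact in $\calH$, and its limit points are polynomials. By (\ref{point}) they are bounded by $y+y^2$, so they lie in the span of $Q_1$ and $Q_2$. With $x_k=[\phi_k]_1$, it follows that $\epsilon_k\asymp|x_k|+|g_k|$.

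By (\ref{rec}),
\[
x_{k+1}=p^{-1}x_k+O(\epsilon_k^2),\qquad g_{k+1}=g_k+O(\epsilon_k^2).
\]
If $|x_k|\ge|g_k|$ for some large $k$, then this inequality persists and $|x_k|$ at least doubles at each later step. That contradicts $\epsilon_k\to0$. Hence $\epsilon_k\asymp|g_k|$, and $g_{k+1}/g_k\to1$. Now apply the elementary fact with $t_k=g_k^2$, both to $x_k$ and to the projection of $\phi_k$ onto the stable modes. \done

{\em Proof of Proposition \ref{flow}.} We first determine $g_k$. We omit the index $k$ where no confusion can arise. By (\ref{point}), Lemma \ref{neutral} and H\"older's inequality, for fixed $r$,
\[
\|(1+y)^r\psi\|\le\|\psi\|^{3/4}\|(1+y)^{4r}\psi\|^{1/4}\le C|g|^{7/4}.
\]
Hence, for fixed $m$,
\begin{align*}
[\phi^2]_m&=g^2[Q_2^2]_m+2g[Q_2\psi]_m+O(|g|^{7/2}),\\
[\phi^3]_2&=g^3[Q_2^3]_2+O(g^4).
\end{align*}
In particular, (\ref{rec}) gives
\[
[\phi_{k+1}]_m=p^{m-2}\Big([\phi_k]_m-\frac{n-1}2[Q_2^2]_m\,g_k^2\Big)+O(|g_k|^3).
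\]
We have $g_{k+1}^2=g_k^2+O(|g_k|^3)$. For $m=1,3,4$ the elementary fact therefore shows that $[\phi_k]_m=x_m^*g_k^2+O(|g_k|^3)$, where
\[
x_m^*=-\frac{n-1}2[Q_2^2]_m\frac{p^{m-2}}{1-p^{m-2}} .
\]
By (\ref{prod}),
\[
x_1^*=\frac{4(n-1)}q,\qquad x_3^*=-\frac{4(n-1)p}q,\qquad x_4^*=-\frac12 .
\]
Since $\|Q_2\|^2=2$, we have $[Q_2Q_m]_2=\frac12[Q_2^2]_m\|Q_m\|^2$. This equals $4,48,72$ for $m=1,3,4$, and it vanishes for $m\ge5$. Also $[Q_2^3]_2=\frac12\|Q_2^2\|^2=744$. The $Q_2$ component of (\ref{rec}) is thus
\begin{equation}\label{g}
g_{k+1}=g_k-b_1g_k^2+b_2g_k^3+O(|g_k|^{7/2}),
\end{equation}
where $b_1=8(n-1)$ and
\begin{align*}
b_2&=-(n-1)(4x_1^*+48x_3^*+72x_4^*)+124(n-1)(n-2)\\
&=(n-1)^2\Big(108+\frac{176p+88p^2}{1-p^2}\Big)=b_1^2(1+\vartheta).
\end{align*}
Taking reciprocals,
\[
g_{k+1}^{-1}=g_k^{-1}+b_1-b_1^2\vartheta g_k+O(|g_k|^{3/2}).
\]
Since $g_k\to0$, this gives first $g_k\sim(b_1k)^{-1}$, then $g_k=(b_1k)^{-1}+O(k^{-2}\ln k)$, and finally
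\begin{equation}\label{gk}
g_k^{-1}=b_1\big(k-\vartheta\ln k+O(1)\big).
\end{equation}
Part (1) follows, because $\epsilon_k\asymp g_k$.

For (2), let $\dot\phi_k=-\partial_\beta F_k$ at $\beta^c$. The derivative inserts the total duration of the strands as a factor. So by (\ref{W}),
\[
0\le\dot\phi_k(y)\le ph_k\,ye^{\epsilon_ky},\qquad\dot\phi_k'(0)=ph_k .
\]
We may differentiate the recursion of Lemma \ref{poisson} by monotone convergence, since $F_k^n$ is convex and decreasing in $\beta$. The result is
\begin{equation}\label{dot}
\dot\phi_{k+1}=n\M(F_k^{n-1}\dot\phi_k).
\end{equation}
Put $u_k=[\dot\phi_k]_1=\int\dot\phi_k\,e^{-y}dy>0$. For large $k$, Lemma \ref{ineq}(4), (\ref{kernel}) and (\ref{Fbound}) give
\[
p^2h_k\le ph_{k+1}=\frac{np}{q^2}\int_0^\infty F_k^{n-1}\dot\phi_k\,e^{-y/q}\,dy\le Cu_k .
\]
Thus $\dot\phi_k\le Cu_kye^{\epsilon_ky}$, and so $\|(F_k^{n-1}-1)\dot\phi_k\|\le Cg_ku_k$.

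It follows from (\ref{dot}) that $u_{k+1}=p^{-1}u_k(1+O(g_k))$. It also follows that $\dot\psi_k=\dot\phi_k-u_kQ_1$ satisfies $\|\dot\psi_{k+1}\|\le\|\dot\psi_k\|+Cg_ku_k$. Dividing by $u_{k+1}$ and iterating, we get $\|\dot\psi_k\|\le Cg_ku_k$.

We can now compute the $Q_1$ component of (\ref{dot}) to the next order. We use $\|\psi_k\|\le Cg_k^2$, the value $[Q_1Q_2]_1=2$, and (\ref{g}):
\[
\frac{pu_{k+1}}{u_k}=1-2(n-1)g_k+O(g_k^2)=\Big(\frac{g_{k+1}}{g_k}\Big)^{1/4}\big(1+O(k^{-2})\big).
\]
Hence $u_k=A_1p^{-k}g_k^{1/4}(1+O(1/k))$ for some $A_1>0$. Finally, (\ref{dot}) and (\ref{der}) give
\[
ph_{k+1}=\dot\phi_{k+1}'(0)=p^{-1}u_k(1+O(g_k)).
\]
Together with (\ref{gk}), this proves (2). \done

\end{document}
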